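\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\emm}{\mathrm e}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\let\eps\varepsilon

\title{Low-Temperature Sampling on All Regular Graphs of Large Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

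\begin{abstract}
We show that sampling from a monotone spin system at low temperature requires neither a random graph nor an expander, unless the system lies exactly on a phase transition. Our algorithms work for every degree $d\ge3$ and on every $d$-regular graph whose girth exceeds a constant. We prove:
\begin{itemize}
\item For the bipartite hard-core model with any fugacities $\lambda_+>\lambda_-$ on the two sides, Glauber dynamics started from the heavier side converges in polynomial time, and the partition function has an FPRAS.
\item For $\lambda_+=\lambda_->\lambda_c(d)$, the problem is \#BIS-hard on $d$-regular bipartite graphs with any prescribed lower bound on the girth. This completes a dichotomy: the hard parameters form the coexistence line, and not the whole non-uniqueness region.
\item Every permissive monotone spin system with a unique and stable dominant phase has an FPRAS and a polynomial-time sampler. On bipartite graphs this covers every temperature and almost every external field.
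\end{itemize}
Galanis and \v{S}tefankovi\v{c} recently derived low-temperature mixing from the smallness of the disagreement components of two independent samples, and verified this on random graphs by planting. We verify it on worst-case graphs. The main step turns a free-energy estimate, whose error is linear in the size of the graph, into exponential tail bounds at every vertex. It proceeds by induction on the edges and exchanges disagreement components with a truncated copy of the system.
\end{abstract}

\section{Introduction}

Beyond the tree uniqueness threshold, a spin system has several locally stable phases, and a sampling algorithm must decide which of them prevails in each part of the input graph. Known low-temperature algorithms make this decision by using global structure: the graph is random, or an expander, or a lattice. Without such structure the expected answer is hardness. For instance, the hard-core model on bipartite graphs of maximum degree $d$ is \#BIS-hard as soon as the fugacity passes the uniqueness threshold~\cite{Cai}.

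Galanis and \v{S}tefankovi\v{c}~\cite{GS} recently gave samplers for the hard-core, Ising and random-cluster models on random regular graphs throughout the low-temperature regime. They ask which properties allow a more universal approach, and they propose one: two independent samples from a phase should differ only in small components. Their verification of this property uses planted models and second moments, so it depends on the randomness of the graph.

We show that, for monotone systems, the randomness can be dropped whenever one stable phase has strictly larger free energy than the others, by however small a constant margin. It is enough that the graph be regular and have no cycles shorter than a constant. For the hard-core model we also show that the remaining case, an exact tie between phases, is as hard as \#BIS.

Constant girth is a weak assumption in this setting. The graph may be a loose network of well-connected pieces of all sizes, each able to sustain the wrong phase for a time exponential in its size. A tree-like ball does not determine the marginal at its centre, because uniqueness fails. Contour arguments do not apply directly either, since a region can have a boundary as large as its volume, while the volume is penalised only by the small margin between the phases.

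\subsection{Our results}

Throughout, $n$ is the number of vertices, and an $\eps$-sample is a random configuration within total variation distance $\eps$ of the Gibbs distribution. Model parameters are fixed constants.\footnote{For the algorithmic statements, assume that the weights are algebraic. The other fixed constants that we use can then be approximated efficiently, and we ignore rounding.}

\subsubsection{Results for bipartite independent sets}

Let $G=(V^+\sqcup V^-,E)$ be bipartite. The hard-core model with fugacities $\lambda_+,\lambda_->0$ gives an independent set $I$ the weight $\lambda_+^{|I\cap V^+|}\lambda_-^{|I\cap V^-|}$. A step of Glauber dynamics resamples a uniformly random vertex conditionally on all the others. Let $\lambda_c(d)=(d-1)^{d-1}/(d-2)^d$.

\begin{theorem}\label{thm:HC}
Let $d\ge3$ and $\lambda_+>\lambda_->0$. There are constants $g,C$ such that the following hold on all $d$-regular bipartite graphs of girth at least $g$.
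\begin{enumerate}
\item For $\eps\in(0,1/2)$, Glauber dynamics started from the independent set $V^+$ gives an $\eps$-sample after $(n/\eps)^C$ steps.
\item The partition function has an FPRAS.
\end{enumerate}
\end{theorem}

The two fugacities may be arbitrarily close. In particular, the theorem applies when both are near some $\lambda>\lambda_c(d)$, where the $d$-regular tree has several Gibbs measures. It cannot be extended to equal fugacities unless \#BIS has an FPRAS.

\begin{theorem}\label{thm:hard}
Let $d\ge3$ and $\lambda_+=\lambda_->\lambda_c(d)$. For every $g$, approximating the hard-core partition function on $d$-regular bipartite graphs of girth at least $g$ is \#BIS-hard under approximation-preserving reductions.
\end{theorem}

For $\lambda_+=\lambda_-\le\lambda_c(d)$ an FPRAS is known~\cite{Weitz,CCYZ}. Every pair of fugacities is therefore classified. On the half-line $\lambda_+=\lambda_->\lambda_c(d)$ the problem is \#BIS-hard at every girth, and everywhere else it is tractable at large girth.

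\subsubsection{Results for monotone spin systems}

Let $q\ge2$ and let $B$ be a nonnegative $q\times q$ matrix. We call $B$ \emph{monotone} if
\[
B(i,j)B(i',j')\ge B(i,j')B(i',j)\qquad\text{for all } i<i',\ j<j',
\]
and \emph{permissive} if it has a strictly positive row and a strictly positive column. Given fields $h=(h^+,h^-)\in\mathbb R^q\times\mathbb R^q$, a configuration $\sigma\in[q]^V$ on a bipartite graph has weight
\[
w(\sigma)=\prod_{u\in V^+}\emm^{h^+(\sigma_u)}\prod_{v\in V^-}\emm^{h^-(\sigma_v)}\prod_{uv\in E,\ u\in V^+}B(\sigma_u,\sigma_v).
\]
If $B$ is symmetric and $h^+=h^-$, this makes sense on any graph. Examples include the Widom--Rowlinson and Blume--Capel models, and height models $B(i,j)=\emm^{-U(i-j)}$ with $U$ finite and convex. The bipartite hard-core model is also an example, after reversing the order of the spins on $V^-$.

For a probability distribution $b$ on the support of $B$, with marginals $b^+,b^-$, set
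\begin{equation}\label{eq:phi}
\varphi_h(b)=\sum_{i,j}b(i,j)\log B(i,j)+\frac{\langle h^+,b^+\rangle+\langle h^-,b^-\rangle}{d}+\Ent(b)-\frac{d-1}{d}\big(\Ent(b^+)+\Ent(b^-)\big),
\end{equation}
where $\Ent$ is Shannon entropy. As in~\cite{GSV15}, the maximisers of $\varphi_h$ are the \emph{dominant phases}. For a distribution $x$ on pairs, let $\rho(x)$ be the maximal correlation of its two coordinates. We say that $(B,h)$ is \emph{single-phase} if there is exactly one dominant phase $x$ and it satisfies the stability condition $(d-1)\rho(x)<1$. Any number of other local maxima is allowed.

\begin{theorem}\label{thm:general}
Let $d\ge3$ and let $B$ be monotone and permissive.
\begin{enumerate}
\item If $(B,h)$ is single-phase, there is a constant $g$ such that, on all $d$-regular bipartite graphs of girth at least $g$, the partition function has an FPRAS and an $\eps$-sample can be drawn in time $(n/\eps)^{O(1)}$. If moreover $B$ is symmetric and $h^+=h^-$, the graphs need not be bipartite.
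\item $(B,h)$ is single-phase for Lebesgue-almost every $h$. If $B$ is symmetric and positive semidefinite, this also holds for almost every $h$ with $h^+=h^-$.
\end{enumerate}
\end{theorem}

These results have limits. The girth and the exponent of the running time are large constants that depend on the parameters, whereas~\cite{GS} obtains $n^{3/2+o(1)}$ steps on random graphs. The Potts model with three or more colours is not monotone and is not covered. We do not settle the complexity of \#BIS itself.

\subsection{Previous Work}

\noindent\textbf{Bipartite independent sets.}
Low-temperature algorithms are known for lattices~\cite{HPR}, for expanders~\cite{JKP,NP}, and for random regular bipartite graphs~\cite{KOT,GS}. On worst-case graphs with unequal sides, Cannon and Perkins~\cite{CP} require an imbalance strong enough for a cluster expansion to converge, and Chen, Liu and Yin~\cite{CLY} work under a tree uniqueness condition. For general bipartite graphs, Liu and Yin~\cite{LY} obtain running time $\exp(\widetilde O(n^{1/3}))$.

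The closest result on our class of graphs is due to Narang~\cite{Nar1}. For a sufficiently large common fugacity, he counts and samples on regular bipartite graphs of girth $g$ in time $\exp(O(n\emm^{-g}))\operatorname{poly}(n/\eps)$, which is exponential at constant girth. The hardness theorem of Cai et al.~\cite{Cai} was extended to regular graphs in~\cite{Nar2}. Theorem~\ref{thm:hard} follows the scheme of~\cite{Cai}, with a wiring that keeps both the regularity and the girth.

\medskip\noindent\textbf{Free energies on tree-like graphs.}
Ruozzi~\cite{Ruozzi} proved that the Bethe approximation is a lower bound for log-supermodular models. Matching asymptotics were obtained for the Ising model in~\cite{DM} and for two-spin systems on regular bipartite graphs in~\cite{SS}. We need an upper bound under arbitrary pinnings, and we include a short proof. It starts from the random pinning idea of~\cite{Mon,RT}. Estimates of this kind determine the partition function only up to a factor exponential in $n$ when the girth is constant.

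\medskip\noindent\textbf{Disagreements and weak Poincar\'e inequalities.}
Exchanging the disagreement components of two samples goes back to van den Berg~\cite{vdB}. The percolated version used here is that of Chayes, Machta and Redner~\cite{CMR} and Sheffield~\cite{Shef}. Huang, Mohanty, Rajaraman and Wu~\cite{HMRW} combined weak Poincar\'e inequalities with annealing. The passage from small components to such an inequality, and the monotone comparison of annealing with Glauber dynamics, are taken from~\cite{GS}. Our main contribution is the bound on the components. Its proof uses a block argument in the style of Hammersley~\cite{Ham}, and a self-improving induction reminiscent of Pirogov--Sinai theory~\cite{Zah}.

\section{Proof Outline/Organization}

We first rewrite the weights so that deleting an edge replaces it by the fields that the dominant phase would exert through it. Every subgraph is then biased towards that phase, and every forest is exactly in it. The algorithm starts from the empty graph and adds the edges one by one. It works as soon as the disagreement components have exponential tails in every subgraph (Section~\ref{sec:alg}).

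On a tree, a long path is unlikely to lie in a component, by the stability condition. To transfer this to the graph, we prove that the spins on any family of well-separated paths, with $N$ vertices in total, have a law at most $\emm^{\eps N}$ times their law on the tree. A large component contains many such paths, so this bound gives the tails.

Free-energy estimates give the bound only when the graph has $O(N)$ vertices (Section~\ref{sec:Z}). We therefore compare the system with its truncation to a neighbourhood of the paths, by exchanging the components that meet the paths. The comparison is cheap when these components are small, which is what we are trying to prove. Induction on the edges removes the circularity. Adding an edge weakens $\emm^{\eps N}$ to at worst $\emm^{2\eps N}$. This weaker bound still gives small components, and the comparison then restores $\emm^{\eps N}$ (Section~\ref{sec:dis}). Theorem~\ref{thm:hard} is proved separately in Section~\ref{sec:hard}.

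\subsection{Preliminaries}

Let $G=(V,E)$ have maximum degree at most $\Delta$, where $\Delta\ge3$. A \emph{centred system} on $G$ consists of positive distributions $\alpha_v$ on $[q]$ and, for each edge $e=uv$, a monotone distribution $x_e$ on $[q]^2$ with marginals $\alpha_u,\alpha_v$. Put $\psi_e(i,j)=x_e(i,j)/(\alpha_u(i)\alpha_v(j))$. For $H\subseteq E$, let
\[
w_H(\sigma)=\prod_{v\in V}\alpha_v(\sigma_v)\prod_{e=uv\in H}\psi_e(\sigma_u,\sigma_v),\qquad Z_H=\sum_\sigma w_H(\sigma),\qquad \mu_H=w_H/Z_H.
\]
Summing over the spin at a leaf removes its edge. Hence, if $H$ is a forest, then $Z_H=1$ and $\mu_H$ is the Markov chain on $H$ with edge marginals $x_e$. A \emph{pinning} $\tau$ assigns spins to some vertices. We write $Z_H(\tau)$ for the total weight of its extensions, and $\mu_H(\tau)=Z_H(\tau)/Z_H$.

A family of \emph{beliefs} $b$ on $H$ consists of distributions $b_v$ on $[q]$ for $v\in V$, and distributions $b_e$ on the support of $x_e$ with marginals $b_u,b_v$ for $e=uv\in H$. With $K_v=\KL(b_v\Vert\alpha_v)$, the Bethe free energy of $w_H$ is
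\begin{equation}\label{eq:Bethe}
\Phi_H(b)=\sum_{e=uv\in H}\big(K_u+K_v-\KL(b_e\Vert x_e)\big)-\sum_{v\in V}K_v.
\end{equation}
Equivalently, $\Phi_H(b)$ is the expectation of $\log w_H$ computed from $b$, plus the Bethe entropy $\sum_{e\in H}\Ent(b_e)-\sum_v(\deg_H(v)-1)\Ent(b_v)$.

\begin{definition}
Let $0<\gamma\le1/2$. A centred system is \emph{$\gamma$-gapped} if the following hold.
\begin{itemize}
\item[(G1)] The entries of each $\alpha_v$ are at least $\gamma$, and the nonzero entries of each $\psi_e$ lie in $[\gamma,1/\gamma]$. Every vertex $v$ has a \emph{safe} spin $s$, meaning that $\psi_{vu}(s,j)>0$ for all neighbours $u$ and all $j$.
\item[(G2)] For every $v$ and $m$, the sum of $\prod_{e\in P}\rho(x_e)$ over paths $P$ with $m$ edges starting at $v$ is at most $\gamma^{-1}(1-\gamma)^m$.
\item[(G3)] For every $H\subseteq E$ and all beliefs $b$ on $H$, we have $\Phi_H(b)\le-\gamma\sum_vK_v$.
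\end{itemize}
\end{definition}

The next two lemmas are finite-dimensional calculations. They are proved in Appendix~\ref{app}, together with the second part of Theorem~\ref{thm:general}.

\begin{lemma}\label{lem:centre}
In the setting of Theorem~\ref{thm:general}(1), with dominant phase $x$, put $x$ on every edge. The resulting centred system satisfies $w=\emm^{\varphi_h(x)|E|}w_E$ and is $\gamma$-gapped for some $\gamma=\gamma(d,B,h)>0$. One value of $\gamma$ serves any compact set of single-phase fields.
\end{lemma}

\begin{lemma}\label{lem:HCphase}
The bipartite hard-core model is single-phase whenever $\lambda_+\ne\lambda_-$.
\end{lemma}

From now until the end of Section~\ref{sec:Z}, the system is $\gamma$-gapped, and constants depend only on $q,\Delta,\gamma$ unless stated otherwise. Set $\kappa=(\gamma^{2\Delta+1}/q)^{\Delta+1}$.

\begin{lemma}\label{lem:kappa}
Under $\mu_H$ conditioned on any feasible pinning, each spin at an unpinned vertex $v$ has probability $0$ or at least $\kappa$. The safe spin has probability at least $\kappa$. Consequently, a feasible pinning of $N$ vertices has probability at least $\kappa^N$.
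\end{lemma}
\begin{proof}
Suppose that the spin $s$ is compatible with the pinned neighbours of $v$. Give the unpinned neighbours their safe spins and give $v$ the spin $s$. This map on feasible configurations is at most $q^{\Delta+1}$-to-one, and it multiplies the weight by at least $\gamma^{(2\Delta+1)(\Delta+1)}$.
\end{proof}

\noindent\textbf{Disagreement components.}
Let $H'\subseteq H$, and draw $X\sim\mu_H$ and $X'\sim\mu_{H'}$ independently. For $e=uv\in H'$, put
\[
p_e=\psi_e(X_u,X_v)\psi_e(X'_u,X'_v),\qquad c_e=\psi_e(X_u,X'_v)\psi_e(X'_u,X_v),
\]
and declare $e$ \emph{open}, independently, with probability $(1-c_e/p_e)_+$. Let $O$ be the set of open edges. A \emph{component} is a connected component of $(V,O)$. We write $u\leftrightarrow v$ if $u,v$ lie in the same component, and $\cC(W)$ for the union of the components meeting $W$. Unless stated otherwise, $H'=H$. The probability of a triple $(X,X',O)$ is
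\begin{equation}\label{eq:triple}
\frac1{Z_HZ_{H'}}\prod_v\alpha_v(X_v)\alpha_v(X'_v)\prod_{e\in O}(p_e-c_e)_+\prod_{e\in H'\setminus O}\min\{p_e,c_e\}\prod_{uv\in H\setminus H'}\psi_{uv}(X_u,X_v).
\end{equation}

\begin{lemma}\label{lem:swap}
Let $S$ be a union of components that meets no edge of $H\setminus H'$. Exchanging $X$ and $X'$ on $S$ preserves~\eqref{eq:triple}. Moreover, if $H'=H$ and both samples are conditioned on the same pinning, then for $u\ne v$ and all $i,j$,
\[
\Pr[u\leftrightarrow v]\le2\Cov(X_u,X_v),\qquad \big|\Cov(\mathbf 1_{X_u=i},\mathbf 1_{X_v=j})\big|\le\tfrac12\Pr[u\leftrightarrow v].
\]
\end{lemma}
\begin{proof}
The exchange interchanges $p_e$ and $c_e$ on the edges leaving $S$, which are closed. It fixes both numbers on all other edges. This proves the first claim.

Exchanging the component of $u$ shows that, for any functions $f,f'$,
\[
\Cov(f(X_u),f'(X_v))=\tfrac12\E\big[(f(X_u)-f(X'_u))(f'(X_v)-f'(X'_v))\mathbf 1_{u\leftrightarrow v}\big].
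\]
This gives the second inequality. By monotonicity, $c_e\ge p_e$ unless $X-X'$ is nonzero and has the same sign at both ends of $e$. Thus $(X_u-X'_u)(X_v-X'_v)\ge1$ whenever $u\leftrightarrow v$, which gives the first.
\end{proof}

\noindent\textbf{Weak Poincar\'e inequalities.}
A chain $P$ that is reversible with respect to $\pi$ has Dirichlet form $\cE_P(f,f)=\frac12\sum_{\sigma,\sigma'}\pi(\sigma)P(\sigma,\sigma')(f(\sigma)-f(\sigma'))^2$. It satisfies an \emph{$(A,\delta)$ weak Poincar\'e inequality} if $\Var_\pi(f)\le A\,\cE_P(f,f)+\delta(\max f-\min f)^2$ for all $f$. Glauber dynamics is an average of projections, so it has nonnegative spectrum and the following lemma applies to it.

\begin{lemma}[{\cite[Lemma 4]{GS}}]\label{lem:warm}
Let $P$ have nonnegative spectrum and satisfy an $(A,\delta)$ weak Poincar\'e inequality with $A\ge1$. If a distribution $\nu$ satisfies $\nu\le K\pi$ pointwise, then $\|\nu P^t-\pi\|_{\TV}\le K(\emm^{-t/(2A)}+\sqrt\delta)$ for all $t\ge0$.
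\end{lemma}

\section{Proof of the Algorithmic Results}\label{sec:alg}

The algorithms rest on the following theorem, which is proved in Section~\ref{sec:dis}. It does not require $G$ to be regular.

\begin{theorem}\label{thm:tails}
There are $g,C_0$, depending only on $q,\Delta,\gamma$, such that the following holds for every $\gamma$-gapped system on a graph of girth at least $g$. For every $H\subseteq E$, two independent samples from $\mu_H$ satisfy
\[
\Pr\big[|\cC(v)|\ge L\big]\le C_0\emm^{-L/C_0}\qquad\text{for all }v\in V,\ L\ge1.
\]
\end{theorem}

\subsection{A weak Poincar\'e inequality}

\begin{lemma}\label{lem:wpi}
In the setting of Theorem~\ref{thm:tails}, for every $H$ and $\delta\in(0,1/2)$, Glauber dynamics for $\mu_H$ satisfies an $((n/\delta)^{O(1)},\delta)$ weak Poincar\'e inequality.
\end{lemma}
\begin{proof}
Choose $L=O(\log(n/\delta))$ so that the event $\mathcal G$ that all components have at most $L$ vertices has probability at least $1-\delta$. For a component $S$, let $X^S$ agree with $X'$ on $S$ and with $X$ elsewhere.

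By Lemma~\ref{lem:swap}, each orbit of triples under exchanges of components is a hypercube with the uniform distribution. Exchanging $X$ and $X'$ entirely is its antipodal map, and $\mathcal G$ is a union of orbits. On an orbit, the mean of $(f(X)-f(X'))^2$ is at most four times the variance of $f(X)$. By the Efron--Stein inequality, this is at most the mean of $\sum_S(f(X)-f(X^S))^2$. Since $\Var_{\mu_H}(f)=\frac12\E(f(X)-f(X'))^2$, we obtain
\[
\Var_{\mu_H}(f)\le\sum_{(\sigma,S,\sigma')}\mu_H(\sigma)(f(\sigma)-f(\sigma'))^2+\delta(\max f-\min f)^2.
\]
Here $S$ ranges over connected sets of at most $L$ vertices, and $\sigma,\sigma'$ over feasible configurations that agree outside $S$.

Join $\sigma$ to $\sigma'$ by first changing the vertices of $S$ to their safe spins, one at a time, and then changing them to their spins in $\sigma'$. This takes at most $2L$ Glauber moves, each of probability at least $\kappa/n$. Every intermediate configuration has probability at least $\emm^{-O(L)}\mu_H(\sigma)$. A given move is used by $\emm^{O(L)}$ triples $(\sigma,S,\sigma')$, because $S$ is connected and contains the updated vertex. Cauchy--Schwarz along the paths bounds the sum by $n\emm^{O(L)}\cE_P(f,f)$.
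\end{proof}

\subsection{Sampling and counting}

\begin{proof}[Proof of Theorem~\ref{thm:general}(1)]
Use the centred system of Lemma~\ref{lem:centre}. List the edges as $e_1,\dots,e_m$ and put $H_i=\{e_1,\dots,e_i\}$. The distribution $\mu_{H_0}$ is a product, and $Z_{H_0}=1$. By Lemma~\ref{lem:kappa}, for any $H$ and $e\in H$,
\begin{equation}\label{eq:ratio}
Z_H/Z_{H\setminus e}=\E_{\mu_{H\setminus e}}[\psi_e]\in[\kappa\gamma,1/\gamma].
\end{equation}
Take a sample from $\mu_{H_{i-1}}$ and reset one endpoint of $e_i$ to its safe spin. By (G1) and~\eqref{eq:ratio}, the resulting law is at most a constant times $\mu_{H_i}$. By Lemmas~\ref{lem:warm} and~\ref{lem:wpi}, a further $(n/\eps)^{O(1)}$ Glauber steps bring it within distance $\eps/m$ of $\mu_{H_i}$. The errors of successive rounds add, so we obtain $\eps$-samples from every $\mu_{H_i}$.

Each ratio~\eqref{eq:ratio} is the mean of a bounded variable and is bounded away from zero. Polynomially many samples therefore estimate all $m$ ratios within relative error $\eps/(4m)$, with probability at least $3/4$. Their product estimates $Z_E$.
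\end{proof}

\begin{remark}
Conditions (G1)--(G3) pass to subgraphs, and $O(\log n)$ further edges can be added by rejection sampling at polynomial cost. Theorem~\ref{thm:general}(1) therefore also holds on regular graphs with $O(\log n)$ cycles shorter than $g$. In particular, it holds on random regular graphs with high probability.
\end{remark}

\subsection{Proof of rapid mixing for Glauber dynamics}

\begin{proof}[Proof of Theorem~\ref{thm:HC}]
The FPRAS follows from Lemma~\ref{lem:HCphase} and Theorem~\ref{thm:general}(1). For the dynamics we use the comparison of~\cite{GS}. Let $\pi_s$ be the hard-core distribution with fugacities $(\lambda_+\emm^s,\lambda_-\emm^{-s})$, and choose $s_0>0$ with $\lambda_-\emm^{-s_0}\le1/(4d^2)$. At $s=s_0$, give disagreements weight $1$ on $V^+$ and weight $2d$ on $V^-$. The coupling with common updates contracts their expected total weight by a factor $1-1/(2n)$ per step, so the dynamics mixes in $O(n\log(n/\eps))$ steps.

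By Lemmas~\ref{lem:centre} and~\ref{lem:HCphase}, Lemma~\ref{lem:wpi} holds uniformly for $s\in[0,s_0]$. Start a chain $Y_t$ from $V^+$ and run it at $s_0$. Then lower $s$ to zero in $\lceil s_0n\rceil$ equal steps, running $(n/\eps)^{O(1)}$ updates at each value. Consecutive distributions have density ratio at most $\emm^2$. By Lemma~\ref{lem:warm}, the final state $Y_T$ is within distance $\eps/n$ of $\pi_0$.

Write $I\preceq J$ if $I\cap V^+\subseteq J\cap V^+$ and $I\cap V^-\supseteq J\cap V^-$. Updates are monotone in this order and in $s$. Let $X_t$ be the dynamics for $\pi_0$ started from $V^+$, and let $X^*_t$ be a stationary copy. Common updates give $X^*_t\preceq X_t\preceq Y_t$. The function $M(I)=|I\cap V^+|-|I\cap V^-|$ is integer-valued and strictly increasing, and its range has length $n$. Hence
\[
\Pr[X_T\ne X^*_T]\le\E[M(Y_T)]-\E[M(X^*_T)]\le\eps.\qedhere
\]
\end{proof}

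\section{Disagreement Components on Graphs of Large Girth}\label{sec:dis}

\subsection{Patterns on separated paths}

Fix positive integers $R$ and $\ell$, to be chosen shortly. In this section distances are measured in $G$. A \emph{segment} is a path in $G$ with $\ell$ vertices. A \emph{pattern} consists of $k\ge1$ segments at pairwise distance greater than $2R$, together with a pinning $\tau$ of their vertex set $W$. Its size is $N=|W|=k\ell$. Let $W_r$ be the set of vertices within distance $r$ of $W$.

For $H\subseteq E$, the \emph{tree probability} of the pattern is
\[
T_H(\tau)=\prod_P\mu_{H\cap E(P)}(\tau|_P)=\prod_{v\in W}\alpha_v(\tau_v)\prod_P\prod_{uv\in H\cap E(P)}\psi_{uv}(\tau_u,\tau_v),
\]
where $P$ ranges over its segments. We call $H$ \emph{$\eps$-dominated} if
\[
\mu_H(\tau)\le\emm^{\eps N}T_H(\tau)\qquad\text{for every pattern.}
\]
Given a pattern and an integer $D\ge1$, let $H^D$ consist of the edges of $H$ with both ends in $W_D$. The following estimate for this truncation is proved in Section~\ref{sec:Z}.

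\begin{lemma}\label{lem:local}
There is $C_1=C_1(q,\Delta,\gamma)$ with the following property. For all $R,\ell,D$ and $\eta>0$ there is $g$ such that, if $G$ has girth at least $g$, then for every $H$ and every pattern,
\[
\mu_{H^D}(\tau)\le\emm^{(C_1/R+\eta)N}\,T_H(\tau).
\]
\end{lemma}

For the rest of this section, set $\eps=\gamma/8$ and $R=\lceil4C_1/\eps\rceil$. Then choose $\ell\ge2$ so large that
\begin{equation}\label{eq:ell}
\emm^{\eps\ell}\ge\frac{16}{\kappa\gamma^3}\quad\text{and}\quad2\emm\,a\theta\le1,\qquad\text{where } a=\ell\Delta^{2R+1},\quad\theta=q^2\gamma^{-1}\emm^{-\gamma\ell/2}.
\end{equation}

\subsection{Domination gives small components}

\begin{lemma}\label{lem:explore}
There are constants $C_0,C_2$ such that the following hold whenever $H'\subseteq H$ are both $2\eps$-dominated, and $X\sim\mu_H$, $X'\sim\mu_{H'}$ are independent.
\begin{enumerate}
\item For all $v$ and $L$, we have $\Pr[|\cC(v)|\ge L]\le C_0\emm^{-L/C_0}$.
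\item For every pattern with $\mu_H(\tau)>0$, we have $\Pr\big[|\cC(W)|\le C_2N\mid X_W=\tau\big]\ge1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove the second claim first. Select open segments greedily, as follows. Let $U$ be the union of $W$ and the segments selected so far. If $\cC(W)$ has no vertex at distance at least $2R+\ell$ from $U$, stop. Otherwise take an open path from $W$ to such a vertex, and select the $\ell$ vertices that follow its last vertex within distance $2R$ of $U$. The new segment is at distance greater than $2R$ from $U$. Its first vertex is at distance exactly $2R+1$ from an earlier segment, original or selected, which we call its parent. If the procedure stops with at most $j$ selected segments, then
\begin{equation}\label{eq:size}
|\cC(W)|\le(N+j\ell)\Delta^{2R+\ell}.
\end{equation}

For a segment $P$ with $E(P)\subseteq H'$, let $o(P)$ be the probability that all its edges are open for two independent samples from $\mu_{E(P)}$. Put $o(P)=0$ for all other segments. Maximal correlation is submultiplicative along a Markov chain, and a spin has variance at most $q^2/4$. So Lemma~\ref{lem:swap} gives $o(P)\le\frac{q^2}2\prod_{e\in P}\rho(x_e)$. By (G2), the weights $\omega(P)=2\emm^{4\eps\ell}o(P)$ of the segments starting at any given vertex sum to at most $2\theta$.

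Fix a possible family $P_1,\dots,P_j$ of selected segments. Apply domination to $X$ on these segments together with the original ones, and to $X'$ on these segments alone. Summing over the spins on $P_1,\dots,P_j$ gives
\begin{equation}\label{eq:family}
\Pr[X_W=\tau,\ P_1,\dots,P_j\text{ are open}]\le\emm^{2\eps N}T_H(\tau)\,2^{-j}\prod_{i=1}^j\omega(P_i).
\end{equation}
The parent relation arranges the segments into a forest rooted at the $k$ original ones. A segment has at most $a$ possible starting vertices for its children, and each is used at most once. Thus the total weight of the possible families of descendants of one segment, with at most $m$ generations, is at most $s_m$, where $s_0=1$ and $s_{m+1}=(1+2\theta s_m)^a$. By~\eqref{eq:ell} and induction, $s_m\le\emm$ for all $m$. Summing~\eqref{eq:family} over the families gives
\[
\Pr[X_W=\tau,\text{ at least $j$ segments are selected}]\le2^{-j}\emm^{k+2\eps N}.
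\]
Divide by $\mu_H(\tau)\ge\kappa^N$ and take $j=\lceil(4+\log_2(1/\kappa))N\rceil$. The result is at most $1/2$, so~\eqref{eq:size} proves the second claim.

For the first claim, run the same procedure from the single root $W=\{v\}$, without prescribing its spin. At least $j$ segments are selected with probability at most $\emm\,2^{-j}$, and~\eqref{eq:size} holds with $N=1$.
\end{proof}

\subsection{Small components allow truncation}

It is important below that $C_2$ does not depend on $D$.

\begin{lemma}\label{lem:truncate}
There is a constant $C_3$ such that, for every pattern and every $D\ge1$, if $H$ and $H^D$ are $2\eps$-dominated, then
\[
\mu_H(\tau)\le2\,(C_3D)^{C_2N/D}\,\mu_{H^D}(\tau).
\]
\end{lemma}
\begin{proof}
Assume that $\mu_H(\tau)>0$, and draw $(X,X',O)$ with $H'=H^D$. By Lemma~\ref{lem:explore}, the event
\[
\mathcal A=\{X_W=\tau,\ |\cC(W)|\le C_2N\}
\]
has probability at least $\mu_H(\tau)/2$. We map $\mathcal A$ into the event $\{X'_W=\tau\}$, which has probability $\mu_{H^D}(\tau)$.

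Put $m=C_2N/D$. For a triple in $\mathcal A$, take the least $r\in\{1,\dots,D\}$ such that at most $m$ vertices of $\cC(W)$ are at distance exactly $r$ from $W$. Let $S$ be the set of vertices joined to $W$ by an open path inside $W_{r-1}$. Let $Q$ be the set of vertices outside $S$ that are joined to $S$ by an open edge. All vertices of $Q$ are at distance exactly $r$ from $W$, so $|Q|\le m$.

Give every vertex of $Q$ its safe spin in both $X$ and $X'$, and close all edges at $Q$. By (G1), this multiplies~\eqref{eq:triple} by at least $\gamma^{(4\Delta+2)m}$. Now $S$ is exactly the union of the components meeting $W$. Since $S\subseteq W_{D-1}$, it meets no edge of $H\setminus H^D$. Exchange $X$ and $X'$ on $S$. By Lemma~\ref{lem:swap} this preserves the probability, and the resulting triple has $X'_W=\tau$.

It remains to count preimages. The image determines $S$, as the union of its components meeting $W$, so the exchange can be undone. The set $Q$ consists of at most $m$ of the at most $\Delta C_2N$ neighbours of $S$, which leaves at most $(\emm\Delta D)^m$ choices. The old spins and edge states at $Q$ have at most $(q^22^\Delta)^m$ choices. The lemma follows with $C_3=\emm\Delta q^22^\Delta\gamma^{-(4\Delta+2)}$.
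\end{proof}

\subsection{Proof of Theorem~\ref{thm:tails}}

Choose $D$ so that $C_2\log(C_3D)/D\le\eps/4$. Then take $g$ from Lemma~\ref{lem:local} with $\eta=\eps/4$. We show by induction on $|H|$ that every $H\subseteq E$ is $\eps$-dominated. The theorem then follows from Lemma~\ref{lem:explore}(1).

For $H=\emptyset$ we have $\mu_H(\tau)=T_H(\tau)$. Let $H\ne\emptyset$ and $e\in H$, and consider a pattern. If $T_H(\tau)=0$, then $\mu_H(\tau)=0$. Otherwise $T_{H\setminus e}(\tau)\le T_H(\tau)/\gamma$. By~\eqref{eq:ratio}, the induction hypothesis and~\eqref{eq:ell},
\[
\mu_H(\tau)\le\frac{\mu_{H\setminus e}(\tau)}{\kappa\gamma^2}\le\frac{\emm^{\eps N}T_H(\tau)}{\kappa\gamma^3}\le\emm^{2\eps N}T_H(\tau),
\]
since $N\ge\ell$. So $H$ is $2\eps$-dominated, and by the induction hypothesis so are all its proper subsets. Lemma~\ref{lem:truncate} therefore applies to every pattern. Together with Lemma~\ref{lem:local}, it gives
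\[
\mu_H(\tau)\le2\,\emm^{\eps N/4}\,\emm^{(C_1/R+\eps/4)N}T_H(\tau)\le\emm^{\eps N}T_H(\tau),
\]
where we used $C_1/R\le\eps/4$ and $2\le\emm^{\eps\ell/4}$. This completes the induction.\qed

\section{Partition Function Estimates}\label{sec:Z}

To prove Lemma~\ref{lem:local}, we bound $Z_H$ from below, bound $Z_H(\tau)$ from above by a Bethe free energy, and then estimate that free energy. We say that beliefs $b$ \emph{respect} $\tau$ if $b_v$ is the point mass at $\tau_v$ for every pinned vertex $v$.

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
For every $H\subseteq E$, we have $Z_H\ge1$.
\end{lemma}
\begin{proof}
Ruozzi~\cite{Ruozzi} proved that if a factor graph on binary variables has nonnegative log-supermodular factors and partition function $Z$, then each of its $k$-covers has partition function at most $Z^k$. Encode a spin $s$ by the bits $(\mathbf 1_{s\ge i})_{i=2}^q$, and extend $\alpha_v$ and $\psi_e$ by zero to invalid encodings. The valid encodings form a sublattice, so these factors are log-supermodular. Hence every $k$-lift of $(V,H)$ has partition function at most $Z_H^k$.

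On the other hand, the average partition function of a $k$-lift is $\exp(k\max_b\Phi_H(b)+o(k))$, by Vontobel~\cite{Von}. The beliefs $(\alpha_v,x_e)$ have $\Phi_H=0$. Let $k\to\infty$.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
For every $\eta>0$ there is $g=g(q,\Delta,\gamma,\eta)$ such that the following holds for any centred system satisfying \textup{(G1)} on an $n$-vertex graph of girth at least $g$. For every $H$ and every feasible pinning $\tau$,
\[
\log Z_H(\tau)\le\max\{\Phi_H(b):b\text{ respects }\tau\}+\eta n.
\]
\end{lemma}
\begin{proof}
Let $t\in(0,1)$ and $r\ge1$ be parameters, and suppose that $g>2r+1$. Draw $X$ from $\mu_H$ conditioned on $\tau$, and put $M=\sum_vX_v$. If $U$ contains each vertex independently with probability $t$, then $t^{-1}\sum_{v\in U}X_v$ estimates $M$ with mean square error at most $q^2n/t$. By Markov's inequality we can fix $U$ with
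\begin{equation}\label{eq:U}
|U|\le3tn,\qquad\E\Var(M\mid X_U)\le3q^2n/t.
\end{equation}
List the vertices as $v_1,\dots,v_n$, and let $\cF_k$ be generated by $X_U$ and $X_{v_1},\dots,X_{v_k}$. Consider the conditional Bethe entropies
\[
S_k=\sum_{uv\in H}\Ent(X_u,X_v\mid\cF_k)-\sum_v(\deg_H(v)-1)\Ent(X_v\mid\cF_k),
\]
and note that $S_n=0$. For a vertex or an edge $A$, let $I_k(A)$ be the mutual information between $X_A$ and $X_{v_k}$ given $\cF_{k-1}$. Then
\[
S_{k-1}-S_k=\sum_{e\in H}I_k(e)-\sum_v(\deg_H(v)-1)I_k(v).
\]

The ball of radius $r$ around $v_k$ in $(V,H)$ is a tree. Its root has $\deg_H(v_k)$ children, and every other vertex $v$ at depth less than $r$ has $\deg_H(v)-1$ children. An edge $e$ from $v$ to a child satisfies $I_k(e)\ge I_k(v)$. Call $v$ \emph{far} if its distance from $v_k$ in $(V,H)$ is at least $r$. It follows that
\[
S_{k-1}-S_k\ge I_k(v_k)-\Delta\sum_{v\text{ far}}I_k(v).
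\]
Since $I_k(v_k)=\Ent(X_{v_k}\mid\cF_{k-1})$, summing over $k$ gives
\begin{equation}\label{eq:entropy}
\Ent(X\mid X_U)\le S_0+\Delta\sum_k\sum_{v\text{ far}}I_k(v).
\end{equation}

We bound the last term using disagreement components. Condition on $\cF_{k-1}$ and take two independent samples from the conditional law. Put $\beta_v=\Pr[v_k\leftrightarrow v]$ and $\chi=\sum_{v\ne v_k}\beta_v$. A component containing $v_k$ and a far vertex has at least $r$ vertices besides $v_k$. So $\beta_v\le\chi/r$ for far $v$. Mutual information is at most the $\chi^2$-divergence from the product of the marginals. By Lemmas~\ref{lem:kappa} and~\ref{lem:swap}, the mutual information of $X_v$ and $X_{v_k}$ is therefore at most $q^2\beta_v^2/(4\kappa^2)$. Its sum over far vertices is at most $q^2\chi^2/(4\kappa^2r)$. By Lemma~\ref{lem:swap} and Cauchy--Schwarz,
\[
\chi^2\le4\Cov(X_{v_k},M\mid\cF_{k-1})^2\le q^2\Var\big(\E[M\mid\cF_k]\bigm|\cF_{k-1}\big).
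\]
The expectations of these variances sum over $k$ to $\E\Var(M\mid X_U)$. By~\eqref{eq:U}, the last term in~\eqref{eq:entropy} is thus at most $\Delta q^6n/(\kappa^2rt)$.

Finally, $\log Z_H(\tau)=\E\log w_H(X)+\Ent(X)$ and $\Ent(X_U)\le3tn\log q$. The quantity $\E\log w_H(X)+S_0$ is the average of $\Phi_H(b)$, where $b$ consists of the vertex and edge marginals of $X$ given $X_U$. These beliefs respect $\tau$. The total error is at most $(3t\log q+\Delta q^6/(\kappa^2rt))n$. Choose $t$ small and then $r$ large.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:local}}

Put $C_1=\Delta\log(1/\kappa)/\gamma$, and suppose that the girth exceeds $2R+\ell$. Then the $R$-neighbourhood of each segment induces a tree. We claim that, for every $F\subseteq E$ and all beliefs $b$ on $F$ that respect the pattern,
\begin{equation}\label{eq:factor}
\Phi_F(b)\le\log T_F(\tau)+C_1N/R.
\end{equation}
The existence of $b$ implies that $T_F(\tau)>0$, and so $T_F(\tau)\ge\kappa^N$. We may assume that $\Phi_F(b)\ge\log T_F(\tau)$. Then (G3) gives $\sum_vK_v\le C_1N/\Delta$.

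For $0\le r<R$, let $F_r$ be the set of edges of $F$ that leave $W_r$. These sets are disjoint, and the term of an edge $uv$ in~\eqref{eq:Bethe} is at most $K_u+K_v$. Hence, for some $r$, the edges of $F_r$ contribute at most $C_1N/R$ to $\Phi_F(b)$. The remaining terms split into one group for $V\setminus W_r$ and one group for the $r$-neighbourhood of each segment.

The first group is at most zero, by (G3) applied with $b_v$ replaced by $\alpha_v$ on $W_r$. The group of a segment $P$ is the Bethe free energy of a forest. There, the beliefs are the marginals of a Markov chain whose entropy equals the Bethe entropy. By the Gibbs variational principle, this group is at most the logarithm of the probability of $\tau|_P$ in the forest. Summing out the vertices off $P$ shows that this probability is $\mu_{F\cap E(P)}(\tau|_P)$. This proves~\eqref{eq:factor}.

Now take $F=H^D$, so that $T_F(\tau)=T_H(\tau)$. We may assume that $\tau$ is feasible. Apply Lemma~\ref{lem:upper} to the system on $W_D$, which has at most $\Delta^{D+1}N$ vertices, with $\eta/\Delta^{D+1}$ in place of $\eta$. Together with Lemma~\ref{lem:lower} and~\eqref{eq:factor}, this gives
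\[
\mu_{H^D}(\tau)\le Z_{H^D}(\tau)\le\emm^{(C_1/R+\eta)N}T_H(\tau)
\]
once the girth is large enough.\qed

\section{Hardness on the Coexistence Line}\label{sec:hard}

Fix $d\ge3$, $\lambda_+=\lambda_-=\lambda>\lambda_c(d)$ and $g\ge3$. Let $y_+>y_->0$ solve $y_\pm=\lambda/(1+y_\mp)^{d-1}$, and put $z_a=1/(1+y_{-a})$ for $a\in\{+,-\}$.

\subsection{A gadget of large girth}

\begin{lemma}\label{lem:gadget}
There are $c>0$ and a randomised algorithm that, given $m$, runs in time $m^{O(1)}$ and with probability $1-o(1)$ outputs a bipartite graph $\Gamma$ whose independent sets are divided into phases $+$ and $-$, such that:
\begin{enumerate}
\item The two sides contain the same number of \emph{terminals}, at least $m^c$. Terminals have degree $d-1$, and all other vertices have degree $d$. The girth and the distances between terminals are at least $g$.
\item The phase probabilities $p_+,p_-$ are at least $1/m$.
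\item In phase $a$, the law of the terminals is pointwise within a factor $1\pm m^{-c}$ of a product law. Under this law, a terminal is unoccupied with probability $z_a$ if it lies in $V^-$, and $z_{-a}$ if it lies in $V^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Sly's random gadget satisfies the last two properties with probability $1-o(1)$. This is~\cite[Theorem 2.1]{Sly}, extended to all $d\ge3$ and $\lambda>\lambda_c(d)$ in~\cite{GGSVY,GSV16}; see also~\cite{Cai}. The core of the gadget is a union of $d$ independent random matchings between two sets of size $(1+o(1))m$. One matching omits a set $U$ of $O(m^{1/4})$ vertices, and the others are perfect. The vertices of $U$ are identified with the leaves of disjoint $(d-1)$-ary trees of depth $\Theta(\log m)$. The roots of these trees are the terminals.

The core has no cycle shorter than $g$, including double edges, with probability $\Omega(1)$, by the standard Poisson limit for short cycles. The expected number of paths of length at most $g$ in the core between distinct vertices of $U$ is $O(|U|^2/m)=o(1)$. A short cycle through a tree would contain such a path. So the first property holds with probability $\Omega(1)$. It can be checked efficiently, and we resample until it holds.
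\end{proof}

\subsection{Connecting gadgets regularly}

To add an \emph{arc} from a gadget $\Gamma_1$ to a gadget $\Gamma_2$, we create the following vertices, always using fresh terminals:
\begin{itemize}
\item $d$ vertices in $V^+$, each adjacent to one terminal of $\Gamma_1$ and $d-1$ terminals of $\Gamma_2$;
\item one vertex in $V^-$ adjacent to $d$ terminals of $\Gamma_1$, and $d-1$ vertices in $V^-$, each adjacent to $d$ terminals of $\Gamma_2$.
\end{itemize}
Each gadget spends equally many terminals on its two sides. Put $S(a)=1+\lambda z_a^d$. Under the product laws of phases $a,a'$, summing over the new vertices contributes the factor $(S(+)S(-))^d\,A(a,a')$, where
\[
A(a,a')=\frac{(1+\lambda z_az_{a'}^{d-1})^d}{S(a)S(a')^{d-1}}.
\]

\begin{lemma}\label{lem:arc}
We have $A(+,+)=A(-,-)=1$ and $0<A(-,+)<A(+,-)<1$.
\end{lemma}
\begin{proof}
The diagonal values are immediate. The other two values are less than $1$ by H\"older's inequality, since $z_+\ne z_-$. The identity $\lambda z_a^{d-1}=y_a$ gives
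\[
A(-a,a)=\frac{y_{-a}}{y_a}\Big(\frac{1+2y_a}{1+y_++y_-}\Big)^d.
\]
Let $\log y$ be uniform on $[\log y_-,\log y_+]$, and put $Y=y/(1+y)$. Then
\[
\E Y=\frac{\log((1+y_+)/(1+y_-))}{\log(y_+/y_-)}=\frac1{d-1}.
\]
By strict concavity,
\[
\frac{\log((1+2y_+)/(1+2y_-))}{\log(y_+/y_-)}=\E\frac{2Y}{1+Y}<\frac{2\,\E Y}{1+\E Y}=\frac2d.
\]
This is equivalent to $A(-,+)<A(+,-)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

For a loopless directed multigraph $\cD$ with $k$ nodes, let $Z_\cD=\sum_{a\in\{+,-\}^k}\prod_{(i,j)\in\cD}A(a_i,a_j)$. We first show that approximating $Z_\cD$ is \#BIS-hard. Cai et al.~\cite[Section 4.1]{Cai} prove the following, after reversing the spins on one side of their bipartite instances. For any fixed $J\in(0,1)$ and $\xi>1$, it is \#BIS-hard to approximate the Ising partition function on multigraphs in which bichromatic edges have weight $J$ and each vertex has a specified activity in $\{\xi,1,1/\xi\}$.

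Two opposite arcs realise an edge with $J=A(+,-)A(-,+)$. Up to a constant factor, an arc to a new pendant node realises the activity $\xi=(1+A(+,-))/(1+A(-,+))$, and an arc from a new pendant node realises $1/\xi$. By Lemma~\ref{lem:arc}, $J<1$ and $\xi>1$, as required.

Now let $\cD$ and an accuracy $\eps$ be given. Take $\Gamma$ from Lemma~\ref{lem:gadget}, with $m$ a large polynomial in $1/\eps$ and the size of $\cD$. Let $\bar\Gamma$ be $\Gamma$ with its sides and the names of its phases interchanged. It satisfies the same properties, and its phase $a$ has probability $p_{-a}$. Build a graph $G_\cD$ as follows.
\begin{itemize}
\item For each node $i$, take copies $\Gamma_i$ and $\bar\Gamma_i$. Join them by $t=O(\log m)$ arcs in each direction, where $J^t\le m^{-2}$.
\item For each arc $(i,j)$ of $\cD$, add an arc from $\Gamma_i$ to $\Gamma_j$.
\item Within each gadget, join the unused terminals on the two sides by a perfect matching.
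\end{itemize}
This graph is bipartite and $d$-regular. Every new cycle passes through a gadget between two distinct terminals, so the girth is at least $g$.

Under the product laws, a matching edge contributes $1-(1-z_+)(1-z_-)$ in either phase. If $\Gamma_i$ has phase $a$, then its probability and the sum over the phase of $\bar\Gamma_i$ together contribute, up to an explicit constant,
\[
p_a(p_{-a}+p_aJ^t)=p_+p_-(1+O(1/m)).
\]
The hard-core partition function of $G_\cD$ is therefore
\[
Z(G_\cD)=(1\pm\eps/10)\,c_\cD\,\big(Z(\Gamma)^2p_+p_-\big)^k\,Z_\cD,
\]
where $c_\cD$ is an explicit product of powers of $S(+)S(-)$ and $1-(1-z_+)(1-z_-)$. Apply the same construction, with the same $\Gamma$, to the digraph with $k$ nodes and no arcs, for which $Z_\cD=2^k$. The unknown factor cancels in the ratio of the two partition functions. Two oracle calls thus approximate $Z_\cD$.\qed

\appendix
\section{Remaining Proofs}\label{app}

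We first record two standard facts about an arbitrary maximiser $x$ of~\eqref{eq:phi}, with marginals $\alpha^\pm$; compare~\cite{GSV15}.

First, $x$ has the same support as $B$. Suppose otherwise. The support of a permissive matrix is a connected bipartite graph, so there is a pair $(i,j)$ with $x(i,j)=0<B(i,j)$ and $\alpha^+(i)+\alpha^-(j)>0$. Moving mass $t$ to this pair increases $\varphi_h$ by at least $d^{-1}t\log(1/t)-O(t)$, a contradiction.

Second, stationarity now gives
\begin{equation}\label{eq:stat}
x(i,j)=\emm^{-\varphi_h(x)}B(i,j)\,\emm^{(h^+(i)+h^-(j))/d}\big(\alpha^+(i)\alpha^-(j)\big)^{(d-1)/d}.
\end{equation}
Writing $K^\pm=\KL(b^\pm\Vert\alpha^\pm)$, we deduce that
\begin{equation}\label{eq:deficit}
\varphi_h(x)-\varphi_h(b)=\KL(b\Vert x)-\tfrac{d-1}d(K^++K^-).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:centre}]
In the non-bipartite case, uniqueness makes $x$ symmetric, so the edges need no orientation. By~\eqref{eq:stat}, $x$ is monotone and (G1) holds for small $\gamma$. Multiplying~\eqref{eq:stat} over the edges gives $w=\emm^{\varphi_h(x)|E|}w_E$. Condition (G2) follows from $(d-1)\rho<1$, where $\rho=\rho(x)$.

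For (G3), write $b=(1+f)x$, so that $f$ has mean zero in $L^2(x)$. Let $\Pi_\pm$ be the conditional expectations given the two coordinates. As $b\to x$,
\[
\KL(b\Vert x)=(\tfrac12+o(1))\|f\|^2,\qquad K^\pm=(\tfrac12+o(1))\|\Pi_\pm f\|^2.
\]
The operator $\Pi_++\Pi_-$ has norm $1+\rho$ on mean-zero functions, and $\frac{d-1}d(1+\rho)<1$. So near $x$, the quantity~\eqref{eq:deficit} is at least a positive constant times $K^++K^-$. The same holds away from $x$, by uniqueness and compactness. Thus, for small $\gamma$ and all $b$,
\[
K^++K^--\KL(b\Vert x)\le\tfrac{1-\gamma}d(K^++K^-).
\]
Summing over the edges of $H$ gives (G3). On a compact set of single-phase fields, the unique maximiser depends continuously on $h$, so all these bounds are uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(2)]
The function $\Psi(h)=\max_b\varphi_h(b)$ is convex and Lipschitz. By Alexandrov's theorem, for almost every $h$ there are a vector $p$ and a constant $C$ with
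\begin{equation}\label{eq:alex}
\Psi(h+u)\le\Psi(h)+\langle p,u\rangle+C\|u\|^2\qquad\text{for all }u\in\mathbb R^{2q}.
\end{equation}
Put $m(b)=(b^+,b^-)/d$. Since $\varphi_h(b)+\langle m(b),u\rangle\le\Psi(h+u)$, optimising over $u$ gives
\[
\Psi(h)-\varphi_h(b)\ge\|m(b)-p\|^2/(4C).
\]
All maximisers therefore have the same marginals. For fixed marginals $\varphi_h$ is strictly concave, so the maximiser $x$ is unique.

Take functions $f_+,f_-$ of the two coordinates, with mean zero and variance one, such that $\Pi_\pm f_\mp=\rho f_\pm$. For $b=(1+t(f_++f_-))x$, the quantity~\eqref{eq:deficit} equals
\[
t^2(1+\rho)\big(1-\tfrac{d-1}d(1+\rho)\big)+o(t^2),
\]
while $\|m(b)-p\|$ has order $t$. Hence $(d-1)\rho<1$.

For the last assertion, we use the matrix-norm formula of~\cite{GSV15}:
\[
\emm^{\Psi(h^+,h^-)}=\max_{r,c\ge0}\frac{r^{\mathsf T}Bc}{\|r\emm^{-h^+/d}\|_{d/(d-1)}\,\|c\,\emm^{-h^-/d}\|_{d/(d-1)}}.
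\]
If $B$ is positive semidefinite, Cauchy--Schwarz gives $2\Psi(h^+,h^-)\le\Psi(h^+,h^+)+\Psi(h^-,h^-)$. Alexandrov's theorem for the restriction of $\Psi$ to the diagonal then yields~\eqref{eq:alex} at almost every diagonal point.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:HCphase}]
We follow a calculation in~\cite[Appendix C]{GS}. Assume that $\lambda_+>\lambda_-$. For a maximiser $x$, let $y$ and $y'$ be the occupation probabilities on $V^+$ and $V^-$, each divided by the probability that both ends of the edge are unoccupied. Then~\eqref{eq:stat} becomes
\[
y(1+y')^{d-1}=\lambda_+,\qquad y'(1+y)^{d-1}=\lambda_-.
\]
If $y<y'$, interchanging the two occupation probabilities increases $\varphi_h$. The equations exclude $y=y'$. So $y>y'$.

Put $f(y)=y(1+y)^{d-1}$. The curve $f(y)f(y')=\lambda_+\lambda_-$, $y\ge y'$, is parametrised by $y$. Along it, define
\[
\Lambda=y(1+y')^{d-1},\qquad \chi=\frac{(d-1)^2yy'}{(1+y)(1+y')}.
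\]
Differentiation gives
\[
\frac{\mathrm d\log\Lambda}{\mathrm d\log y}=\frac{(1+y')(1-\chi)}{1+dy'},\qquad\frac{\mathrm d\log\chi}{\mathrm d\log y}=\frac{d(y'-y)}{(1+y)(1+dy')}.
\]
Thus $\chi$ is strictly decreasing, and $\Lambda$ decreases while $\chi>1$ and increases afterwards. At $y=y'$ we have $\Lambda=\sqrt{\lambda_+\lambda_-}<\lambda_+$. Hence exactly one point of the curve has $\Lambda=\lambda_+$, and $\chi<1$ there. Since $\chi=(d-1)^2\rho(x)^2$, the dominant phase is unique and stable.
\end{proof}

\end{document}
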